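\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}
{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sgn}{\operatorname{sign}}

\begin{document}
\title{Non-Decaying Vorticity without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the $2D$ Euler equation on the whole plane for vorticities with no decay and no symmetry. Elgindi and Jeong proved global existence and uniqueness for bounded vorticity which is $m$-fold rotationally symmetric, $m\ge3$. We remove the symmetry assumption. For every bounded initial vorticity, the solutions with subquadratic velocity are in one-to-one correspondence with four arbitrary locally bounded functions of time, which record the mean velocity and the mean strain in the unit disk. The same holds for vorticities of size $o(\log\log|x|)$, and here $o$ cannot be replaced by $O$.

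We then determine for which growth rates the strain can be normalized at infinity instead. If the initial velocity grows at most like $h(|x|)$, where $\int_1^\infty h(r)r^{-2}dr<\infty$, there is a global solution with sublinear velocity, and it is unique up to a change of frame. For general bounded vorticity this was known for $h(r)=r^\alpha$, $\alpha<1/2$. If the integral diverges, there are smooth $4$-fold symmetric data with this growth which have infinitely many sublinear solutions.
\end{abstract}

\tableofcontents

\section{Introduction}
The maximum of the vorticity of a planar ideal fluid is conserved in time and invariant under dilations of space. One would therefore like to solve the equations of motion with no other information. The difficulty lies at infinity. Each dyadic annulus of a bounded vorticity can exert a strain of order one on the fluid it encloses, and these strains need not be summable. Existing theories avoid this by assuming decay of the vorticity, slow growth of the velocity, or a symmetry which cancels the strain. In this paper we treat the strain as part of the data, and show that it is the only obstruction besides the choice of a frame.

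\subsection{The $2D$ Euler equation}
The velocity $u$ and the vorticity $\omega=\partial_1u_2-\partial_2u_1$ satisfy
\begin{equation}\label{eq:Euler}
\partial_t\omega+\nabla\cdot(u\omega)=0,\qquad \nabla\cdot u=0,\qquad \omega(0)=\omega_0 .
\end{equation}
This is the curl of $\partial_tu+u\cdot\nabla u+\nabla p=0$. For $\omega_0\in L^1\cap L^\infty$, Yudovich \cite{Y1} constructed a unique global solution with $u=K*\omega$, where $K(x)=x^\perp/(2\pi|x|^2)$ and $x^\perp=(-x_2,x_1)$. The question of what remains when $\omega_0$ is only bounded goes back to Benedetto, Marchioro, and Pulvirenti \cite{BMP} and to Lions \cite{L}; see \cite{EJ}.

Put $\sigma(x)=\log\log(16+|x|)$, so that $\sigma\ge1$. By a \emph{solution} on $[0,T]$ we mean a field $u\in L^\infty_{loc}([0,T]\times\R^2)$ which satisfies \eqref{eq:Euler} in the weak sense, such that
\begin{equation}\label{eq:class}
|\omega(t,x)|\le C\sigma(x)\ \text{ for some } C,\qquad u(t,x)=o(|x|^2)\ \text{ as } |x|\to\infty\ \text{ for a.e. } t .
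\end{equation}
A solution is \emph{global} if it is a solution on every $[0,T]$. Nothing is assumed about the pressure. We always take the representative of $\omega$ which is weakly continuous in time.

\subsection{Bounded vorticity and the local strain}
Under \eqref{eq:class}, the vorticity determines the velocity up to an element of the four-dimensional space
\[
\cH=\{x\mapsto a+Sx:\ a\in\R^2,\ S \text{ a symmetric traceless matrix}\}.
\]
The constant $a$ can be absorbed in a change of frame. The strain $S$ cannot, since it deforms the vorticity. Let $\cP u\in\cH$ be the best approximation of $u$ in $L^2$ of the unit disk. Its coefficients are the mean of $u$ and a weighted mean of the symmetric part of $\nabla u$ over the disk.

\begin{customthm}{A}[Existence and uniqueness for bounded vorticity]\label{ThmA}
Let $\omega_0\in L^\infty(\R^2)$ and $\ell\in L^\infty_{loc}([0,\infty);\cH)$. There is exactly one global solution with initial vorticity $\omega_0$ such that $\cP u(t)=\ell(t)$ for a.e.\ $t$. Its vorticity is transported by the flow of $u$, and
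\[
|u(t,x)|\le C\big(\|\omega_0\|_{L^\infty}+|\ell(t)|\big)(1+|x|)\log(2+|x|).
\]
\end{customthm}

Thus $u\mapsto\cP u$ is a bijection from the set of \emph{all} global solutions with initial vorticity $\omega_0$ onto $L^\infty_{loc}([0,\infty);\cH)$. To prescribe an initial velocity $u_0=o(|x|^2)$, one takes $\ell$ continuous with $\ell(0)=\cP u_0$. No nonzero element of $\cH$ is $m$-fold symmetric when $m\ge3$, so the theorem of Elgindi and Jeong is the case of symmetric $\omega_0$ and $\ell=0$. The examples in Section \ref{sec:examples} show that neither the datum $\ell$, nor the condition $u=o(|x|^2)$, nor the logarithm can be removed.

\subsubsection*{Previous results}
Serfati \cite{S} proved well-posedness for bounded velocity and vorticity, and Kelliher \cite{Ke} showed that such solutions are determined by their data and one vector-valued function of time. Theorem \ref{ThmA} gives the corresponding classification with no bound on the velocity. Elgindi and Jeong \cite[Theorem A]{EJ} treated all bounded vorticities with $m$-fold symmetry, $m\ge3$, within the class of symmetric solutions, and gave examples of what goes wrong for $m=1,2$. Choi \cite{Ch} has extended their theorem to sectors of any acute angle.

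Without symmetry, growth $|x|^\alpha$ of the velocity, $\alpha<1$, was allowed in \cite{BMP} provided $\omega_0\in L^p\cap L^\infty$ with $\alpha p<2$. For merely bounded vorticity, Cozzi and Kelliher \cite{CK} obtained local well-posedness for growth $h(|x|)$ with $\int_1^\infty h^2r^{-2}dr<\infty$, and global existence for certain logarithmic rates. Cobb and Koch \cite{CoK} proved global well-posedness for $\alpha<1/2$. To our knowledge this is the best previous global result without decay or symmetry. Chae and Wolf \cite{CW} proved local well-posedness, with a prescribed pressure, for Lipschitz velocities whose oscillations about affine maps are summable over all dyadic scales.

\subsection{Sublinear velocities}
It is natural to try to dispense with $\ell$ by requiring the strain to vanish at infinity. Call a solution on $[0,T]$ \emph{sublinear} if $u(t,x)=o(|x|)$ uniformly in $t\in[0,T]$. This property is preserved by the \emph{changes of frame}
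\begin{equation}\label{eq:frame}
u(t,x)\longmapsto u(t,x+X(t))-X'(t),\qquad X\text{ Lipschitz},\quad X(0)=0 .
\end{equation}

\begin{customthm}{B}[The threshold for sublinear solutions]\label{ThmB}
Let $h:[1,\infty)\to(0,\infty)$ be nondecreasing, with $h(r)/r$ nonincreasing.
\begin{enumerate}
\item Suppose that $\int_1^\infty h(r)r^{-2}dr<\infty$. Let $u_0$ be divergence-free with bounded vorticity and
\begin{equation}\label{eq:growth}
\Big(\frac1{\pi R^2}\int_{|x|<R}|u_0|^2\,dx\Big)^{1/2}\le h(R),\qquad R\ge1 .
\end{equation}
Then there is a global sublinear solution with $u(0)=u_0$. On any time interval, it is the only sublinear solution up to a change of frame. If $h(r)/r^\epsilon$ is nondecreasing for some $\epsilon>0$, then $u(t)$ satisfies \eqref{eq:growth} with $C_Th$ in place of $h$ for $t\le T$.
\item Suppose that $\int_1^\infty h(r)r^{-2}dr=\infty$. There is a smooth, $4$-fold symmetric, divergence-free $u_0$ satisfying \eqref{eq:growth}, with vorticity tending to zero at infinity, which has infinitely many sublinear solutions on $[0,1]$. No two of them are related by a change of frame.
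\end{enumerate}
\end{customthm}

The first part covers $|x|^\alpha$ for every $\alpha<1$, and $|x|/(\log|x|)^a$ for every $a>1$. The second shows that it fails for $|x|/\log|x|$. Cozzi and Kelliher \cite{CK} proposed extending the theorem of \cite{EJ} to $2$-fold symmetric flows with growth slightly below linear. Under the integral condition no symmetry is needed, and without it $2$-fold symmetry does not help, since the solutions in the second part all have that symmetry. We do not claim that those solutions are $O(h(|x|))$.

\subsection{Vorticity which grows at infinity}
The proof of Theorem \ref{ThmA} allows the vorticity to be slightly unbounded.

\begin{customthm}{C}[The threshold for growing vorticity]\label{ThmC}
The existence and uniqueness assertion of Theorem \ref{ThmA} holds for every $\omega_0\in L^\infty_{loc}(\R^2)$ with $\omega_0=o(\log\log|x|)$. If only $\omega_0=O(\log\log|x|)$, there is a unique local solution, but for $\omega_0=\sigma(x)\sgn(x_1x_2)$ and $\ell=0$ it leaves the class \eqref{eq:class} in finite time.
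\end{customthm}

The double logarithm is the counterpart at infinity of the local singularities admitted in \cite{Y2}. Faster growth of the vorticity is allowed in \cite{Th}, locally in time, under structural assumptions and for velocities below square-root growth.

\subsection{Outline of the paper}
Section \ref{sec:EU} proves Theorem \ref{ThmA} and the positive part of Theorem \ref{ThmC}. The main tool is an energy inequality at each dyadic scale for the difference of two solutions modulo $\cH$ (Lemma \ref{lem:energy}). The logarithmic growth of the velocity at infinity turns out to cost no more than its logarithmic failure to be Lipschitz. Theorem \ref{ThmB} is proved in Section \ref{sec:sub}, and the breakdown in Theorem \ref{ThmC} in Section \ref{sec:blow}.

Several ingredients come from earlier work. The $L^p$ optimization is Yudovich's \cite{Y1}. Local energy estimates on large balls, and their use for global existence, appear in \cite{CoK}. Dyadic oscillations modulo affine maps, and uniqueness modulo \eqref{eq:frame}, appear in \cite{CW}. The examples use the leading-order strain of vorticities odd in both variables, as in Kiselev and \v{S}ver\'ak \cite{KS}, and lacunary sums of such vorticities, as in Bourgain and Li \cite{BL}. A Riccati mechanism related to that of Section \ref{sec:blow} was used for local singularities in \cite{EMS}.

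\section{Existence and uniqueness without symmetry}\label{sec:EU}
Let $B_k=\{|x|<2^k\}$. A \emph{normalization} is a bounded linear map $\cP:L^2(B_n;\R^2)\to\cH$, for some $n\ge0$, which is the identity on $\cH$. The projection used in the introduction is one example, and we will need others.

\begin{theorem}\label{thm:main}
Let $\cP$ be a normalization, $\ell\in L^\infty(0,T;\cH)$, and $\omega_0/\sigma\in L^\infty(\R^2)$.
\begin{enumerate}
\item There is at most one solution on $[0,T]$ with initial vorticity $\omega_0$ and $\cP u=\ell$.
\item Such a solution exists if $T\limsup_{|x|\to\infty}|\omega_0|/\sigma<c$, where $c>0$ depends only on $\cP$. Every solution has a flow $\Phi_t$ of measure-preserving homeomorphisms, and $\omega(t)=\omega_0\circ\Phi_t^{-1}$.
\item If $\omega_0^n\to\omega_0$ weakly-$*$ in $L^\infty(\R^2)$ and $\ell^n\to\ell$ weakly-$*$ in $L^\infty(0,T;\cH)$, then $\Phi^n\to\Phi$ and $u^n-\ell^n\to u-\ell$ locally uniformly on $[0,T]\times\R^2$.
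\end{enumerate}
\end{theorem}

\subsection{Examples}\label{sec:examples}
Here $\cP$ is the projection from the introduction. Throughout the paper, $D=\operatorname{diag}(1,-1)$.

\begin{example}[Potential flows]
If $\omega_0=0$, the solution is $u=\ell(t)$. The field $u=t\nabla(x_1^3-3x_1x_2^2)$ also solves \eqref{eq:Euler} with $\omega_0=0$, and it has $\cP u=0$. So quadratic growth destroys uniqueness.
\end{example}

\begin{example}[Symmetric data]\label{ex:sym}
For $O\in O(2)$, the map $u\mapsto O^{-1}u(t,Ox)$ preserves solutions and commutes with $\cP$, as it does with the projection for any radial weight. By uniqueness, a solution inherits every such symmetry shared by $\omega_0$ and $\ell$. For $m$-fold symmetric $\omega_0$ with $m\ge3$, the only symmetric choice is $\ell=0$. For $m=2$, the symmetric solutions correspond to $\ell=S(t)x$. If $\omega_0$ is odd in both variables, the solutions with this symmetry correspond to $\ell=s(t)Dx$.
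\end{example}

\begin{example}[The infinite cross]
Take $\omega_0=\sgn(x_1x_2)$ and $\ell=s(t)Dx$. The quadrants are invariant, so $\omega(t)=\omega_0$. The velocity has size $|x|\log|x|$ at infinity, as one sees from \eqref{eq:hyperbolic} below.
\end{example}

\subsection{Proof of Theorem \ref{thm:main}}
We first set up the dyadic quantities and the Biot-Savart law. We then prove the energy inequality, deduce uniqueness, and finally construct the solution.

Fix a radial $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_0$. Put $\chi=\zeta^2/\int\zeta^2$ and $\chi_k=4^{-k}\chi(2^{-k}\cdot)$, and note that $|\nabla\chi|\lesssim\chi^{1/2}$. Let
\[
P_kv=U_k[v]+S_k[v]x
\]
be the orthogonal projection of $v$ onto $\cH$ in $L^2(\chi_k\,dx)$, so that $U_k[v]=\int\chi_kv$. Define
\[
N_k[v]=2^{-k}\Big(\int\chi_k|v|^2\Big)^{1/2},\qquad A_k[v]=N_k[P_kv],\qquad E_k[v]=N_k[v-P_kv].
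\]
The rescaling $u\mapsto2^{-k}u(t,2^kx)$ preserves \eqref{eq:Euler} and shifts the indices of these three quantities by $k$.

\begin{lemma}\label{lem:proj}
For $j\ge k\ge0$ we have $A_k\approx2^{-k}|U_k|+|S_k|$, and
\begin{gather}
2^{-k}|U_{k+1}-U_k|+|S_{k+1}-S_k|\lesssim E_{k+1},\label{eq:step}\\
N_j[v-P_kv]\lesssim\sum_{i=k}^jE_i,\qquad A_j\le A_k+C\sum_{i=k+1}^jE_i,\label{eq:chain}\\
2^{-k}|U_k|\lesssim2^{-k}|U_0|+\sum_{i=0}^k2^{i-k}E_i .\label{eq:U}
\end{gather}
\end{lemma}
\begin{proof}
Since $\chi$ is radial, $N_k[a+Sx]^2=4^{-k}|a|^2+c|S|^2$, which is nonincreasing in $k$. From $\chi_k\le4\chi_{k+1}$ and $P_{k+1}v-P_kv=P_k(P_{k+1}v-v)$ we get $N_k[P_{k+1}v-P_kv]\le4E_{k+1}$. This is \eqref{eq:step}, and the rest follows by telescoping.
\end{proof}

A nondecreasing sequence $(M_k)_{k\ge0}$ is a \emph{majorant} of $\omega$ if $|\omega|\le M_k$ on $B_k$ and $M_j\le(1+j-k)M_k$ for $j\ge k$. Bounded vorticities have constant majorants, and if $|\omega|\lesssim\sigma$ we may take $M_k=C\log(3+k)$. For a vorticity with a majorant, set
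\[
\cK_k\omega(x)=\int_{\R^2}\Big[K(x-y)-\mathbf 1_{|y|>2^k}\big(K(-y)+\nabla K(-y)x\big)\Big]\omega(y)\,dy .
\]
The kernel is $O(|x|^2|y|^{-3})$ for $|y|>\max(2^k,2|x|)$. For each $y\ne0$ the subtracted field belongs to $\cH$. Hence $\cK_k\omega$ is divergence-free with vorticity $\omega$, and $\cK_k\omega-\cK_0\omega\in\cH$.

\begin{lemma}[Biot-Savart law]\label{lem:BS}
Let $(M_k)$ be a majorant of $\omega$. The divergence-free fields $u$ with vorticity $\omega$ and $N_k[u]=o(2^k)$ are exactly the elements of $\cK_0\omega+\cH$. For such $u$, both $w=\cK_k\omega$ and $w=u-P_ku$ satisfy, for $x,x'\in B_{k+1}$ and $p\ge2$,
\begin{equation}\label{eq:local}
\begin{gathered}
|w(x)|\lesssim2^kM_k,\qquad \Big(4^{-k}\int_{B_{k+1}}|\nabla w|^p\Big)^{1/p}\lesssim pM_k,\\
|w(x)-w(x')|\lesssim M_k|x-x'|\log\frac{2^{k+3}}{|x-x'|}.
\end{gathered}
\end{equation}
In particular, for $j\ge k$,
\begin{equation}\label{eq:far}
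E_k[u]\lesssim M_k,\qquad A_j[u]\le A_k[u]+C(j-k)M_j,\qquad \sup_{B_{j+1}}|u|\lesssim2^j(A_j[u]+M_j).
\end{equation}
\end{lemma}
\begin{proof}
By scaling, take $k=0$ in \eqref{eq:local}. On $B_1$, the field $\cK_0\omega$ differs from $K*(\mathbf 1_{B_2}\omega)$ by a field with $C^1$ norm at most $C\sum_j2^{-j}M_j\lesssim M_0$. So \eqref{eq:local} for $\cK_0\omega$ follows from the classical Calder\'on--Zygmund and log-Lipschitz estimates for bounded, compactly supported vorticity \cite{MB}. If $u\in\cK_0\omega+\cH$, then $u-P_ku=\cK_k\omega-P_k\cK_k\omega$, which gives \eqref{eq:local} for $u-P_ku$. With \eqref{eq:chain} we obtain \eqref{eq:far}, and so $\cK_0\omega=O(|x|\log^2|x|)$. Finally, a divergence-free and curl-free field with $N_k=o(2^k)$ is harmonic and subquadratic. It is therefore affine and lies in $\cH$.
\end{proof}

Thus any solution has the form $u(t)=\cK_0\omega(t)+\ell(t)$ with $\ell\in L^\infty(0,T;\cH)$. The field $u(t)-P_ku(t)$ depends only on $\omega(t)$, so it is defined for every $t$.

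\begin{lemma}[Energy inequality]\label{lem:energy}
Let $u,\tilde u$ be solutions on $[0,T]$ whose vorticities have a common majorant $(M_k)$ for all $t$. Put
\[
v=u-\tilde u,\qquad E_k=E_k[v(t)],\qquad \Lambda_k=M_k+A_k[u(t)]+A_k[\tilde u(t)].
\]
Then $E_k$ is Lipschitz in time, and for a.e.\ $t$,
\begin{equation}\label{eq:energy}
\frac{d}{dt}E_k\le C\Lambda_k\sum_{j\ge k}2^{-\frac34(j-k)}E_j+CM_k\Big(A_k[v]+E_k\log\frac{C_1M_k}{E_k}\Big),
\end{equation}
with absolute constants $C,C_1$. If $\tilde u=0$, the second term on the right may be omitted.
\end{lemma}

\begin{proof}
By scaling, take $k=0$. Write $q=P_0v$, $w=v-q$, and $V=\tilde u+q$, so that $u=V+w$. By \eqref{eq:far},
\begin{equation}\label{eq:size}
|u|+|\tilde u|+|V|\lesssim2^j(1+j)^2\Lambda_0\qquad\text{on }B_{j+1}.
\end{equation}
Together with \eqref{eq:local}, this shows that $G=u\cdot\nabla u-\tilde u\cdot\nabla\tilde u$ satisfies $\|G\|_{L^2(B_j)}\lesssim4^j(1+j)^4\Lambda_0^2$.

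\medskip
(i) The energy identity
\smallskip

Let $\xi\in L^2(\chi\,dx)$ be orthogonal to $\cH$, and decompose
\[
\chi\xi=Z_\xi+\nabla\Theta,\qquad Z_\xi=\nabla^\perp\psi,\qquad \psi=\Delta^{-1}\nabla\times(\chi\xi),\qquad\Theta=\Delta^{-1}\nabla\cdot(\chi\xi).
\]
Then $\|Z_\xi\|_{L^2}\lesssim N_0[\xi]$. Up to constants, $\Theta(x)$ and $\psi(x)$ are the integrals of $\chi\xi$ against $\nabla_y\log|x-y|$ and $\nabla_y^\perp\log|x-y|$. The first-order Taylor polynomials of these two fields at $y=0$ belong to $\cH$, and may be subtracted. Therefore
\begin{equation}\label{eq:decay}
|\nabla^m\psi(x)|+|\nabla^m\Theta(x)|\lesssim N_0[\xi]\,|x|^{-3-m},\qquad|x|\ge4,\quad m=0,1,2 .
\end{equation}
For smooth compactly supported $\varphi$, equation \eqref{eq:Euler} gives $\frac d{dt}\int v\cdot\nabla^\perp\varphi=-\int G\cdot\nabla^\perp\varphi$. By density this holds for compactly supported $\varphi\in H^1$. Take $\varphi=\zeta(x/R)\psi$ and let $R\to\infty$. By \eqref{eq:decay} and the bounds on $v$ and $G$, the errors are $O(R^{-1}\log^4R)$. The same cutoff shows that $\int v\cdot\nabla\Theta=0$, and it justifies the integrations by parts below. Hence
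\[
\frac d{dt}\int\chi\,w\cdot\xi=-\int G\cdot Z_\xi,\qquad\Big|\int G\cdot Z_\xi\Big|\lesssim\Lambda_0^2N_0[\xi].
\]
It follows that $t\mapsto w(t)$ is Lipschitz with values in the Hilbert space $\cH^\perp\subset L^2(\chi\,dx)$. For a.e.\ $t$ we may then take $\xi=w(t)$:
\begin{equation}\label{eq:identity}
E_0\frac d{dt}E_0=-\int G\cdot Z,\qquad Z=Z_w=\chi w-\nabla\Theta .
\end{equation}
Here $\Delta\Theta=\nabla\chi\cdot w$, so $\|\nabla^2\Theta\|_{L^2}=\|\nabla\chi\cdot w\|_{L^2}\lesssim E_0$.

\medskip
(ii) The estimates
\smallskip

Both $V$ and $\tilde u$ have vorticity $\tilde\omega$. From $V\cdot\nabla V=\tilde\omega V^\perp+\frac12\nabla|V|^2$ and the same identity for $\tilde u$, we find
\[
G=u\cdot\nabla w+w\cdot\nabla V+\tilde\omega\,q^\perp+\tfrac12\nabla(|V|^2-|\tilde u|^2).
\]
The gradient does not contribute to \eqref{eq:identity}. Integrating by parts,
\begin{align*}
E_0\frac d{dt}E_0={}&\frac12\int|w|^2u\cdot\nabla\chi-\int\sum_{a,b}(u_aw_b+w_aV_b)\partial_a\partial_b\Theta\\
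&-\int\chi\,w\cdot(w\cdot\nabla V)-\int\tilde\omega\,q^\perp\cdot Z\ =:\ I_1+I_2+I_3+I_4 .
\end{align*}
By \eqref{eq:chain}, $\|w\|_{L^2(B_j)}\lesssim4^j\sum_{i\le j}E_i$. Since $|\nabla\chi|\lesssim\chi^{1/2}$, we get $|I_1|\lesssim\Lambda_0E_0(E_0+E_1)$. Next, $\|\nabla^2\Theta\|_{L^2(B_j\setminus B_{j-1})}\lesssim2^{-4j}E_0$ by \eqref{eq:decay} and the global $L^2$ bound. With \eqref{eq:size} this yields
\[
|I_2|\lesssim\Lambda_0E_0\sum_{j\ge0}(1+j)^22^{-j}\sum_{i\le j}E_i\lesssim\Lambda_0E_0\sum_{i\ge0}2^{-3i/4}E_i .
\]
For $I_3$, write $V=P_0u+(\tilde u-P_0\tilde u)$. The first part contributes at most $C\Lambda_0E_0^2$. By \eqref{eq:local}, $|w|\le C_0M_0$ on $B_1$, and in particular $E_0\le C_0M_0$. By H\"older's inequality and \eqref{eq:local}, the second part contributes at most
\[
CpM_0(C_0M_0)^{2/p}E_0^{2-2/p},\qquad p\ge2 .
\]
Take $C_1=e^2C_0$ and $p=\log(C_1M_0/E_0)$. The last expression is then at most $CM_0E_0^2\log(C_1M_0/E_0)$. Finally, $|\tilde\omega q|\lesssim2^j(1+j)M_0A_0[v]$ on $B_j$, so \eqref{eq:decay} gives $|I_4|\lesssim M_0A_0[v]E_0$.

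Dividing by $E_0$ proves \eqref{eq:energy} where $E_0>0$, and $\frac d{dt}E_0=0$ a.e.\ on the set where $E_0=0$. If $\tilde u=0$, then $I_4$ and the second part of $I_3$ vanish.
\end{proof}

Put
\[
L(y)=\log(16+1/y),\qquad\mu(y)=yL(y)\log L(y),\qquad\mu(0)=0 .
\]
The function $\mu$ is increasing, $\mu(y)\ge y$, and $\int_0^1dy/\mu(y)=\infty$. We use Osgood's lemma in the following form \cite[Lemma 3.4]{BCD}. If a bounded $Y\ge0$ satisfies $Y(t)\le\delta+C\int_0^t\mu(Y)$ on $[0,T]$, then $Y$ is bounded by a function of $\delta$ and $CT$ which tends to zero with $\delta$. In particular $Y=0$ if $\delta=0$.

\begin{lemma}[Uniqueness]\label{lem:unique}
Two solutions on $[0,T]$ with the same initial vorticity and $\cP u=\cP\tilde u$ coincide.
\end{lemma}
\begin{proof}
After rescaling, $\cP$ is bounded on $L^2(B_0)$. We use the notation of Lemma \ref{lem:energy} with $M_k=C\log(3+k)$, and allow constants to depend on $\cP$ and the two solutions. By \eqref{eq:far}, $\Lambda_k\lesssim(1+k)\log(3+k)$. Since $\cP v=0$, we have $P_0v=\cP(P_0v-v)$. Hence $A_0[v]\lesssim E_0$, and $A_k[v]\lesssim\sum_{i\le k}E_i$ by \eqref{eq:chain}.

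Let $y_k=2^{-k/2}E_k$ and $Y=\sup_{k\ge0}y_k$, so that $Y(0)=0$. The bound $E_k\lesssim M_k$ gives $y_k\lesssim2^{-k/4}$. Whenever $y_k>0$, it follows that
\[
1+k\lesssim L(y_k),\qquad M_k\lesssim\log L(y_k),\qquad\log\frac{C_1M_k}{E_k}\lesssim L(y_k).
\]
Multiply \eqref{eq:energy} by $2^{-k/2}$ and use $M_k\le(1+k-i)M_i$ for $i\le k$. This gives
\[
\frac d{dt}y_k\lesssim\sum_{j\ge k}2^{-(j-k)/4}\mu(y_j)+\sum_{i\le k}(1+k-i)2^{-(k-i)/2}\mu(y_i)+\mu(y_k)\lesssim\mu(Y).
\]
Thus $Y(t)\lesssim\int_0^t\mu(Y)$, and $Y=0$. So $v(t)\in\cH$, and $v=\cP v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion is Lemma \ref{lem:unique}. For the others, let
\[
\mathcal U[\omega,\ell]=\cK_0\omega-\cP\cK_0\omega+\ell .
\]
If $|\omega|\le a+\epsilon\sigma$ with $a,\epsilon\ge0$, then $C(a+\epsilon\log(3+k))$ is a majorant. By \eqref{eq:far}, $u=\mathcal U[\omega,\ell]$ satisfies
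\begin{equation}\label{eq:speed}
|u(x)|\lesssim(1+|x|)\log(2+|x|)\,(a+\epsilon\sigma(x)+|\ell|),\qquad|u||\nabla\sigma|\le C_2(a+\epsilon\sigma+|\ell|),
\end{equation}
with constants depending only on $\cP$. Time-dependent fields with these bounds are locally log-Lipschitz and divergence-free, and $\sigma$ grows at most exponentially along their trajectories in either direction of time. They therefore generate measure-preserving homeomorphisms of the plane.

\medskip
(i) Approximate solutions
\smallskip

Let $c=1/C_2$. Choose $a(0),\epsilon(0)\ge0$ with $|\omega_0|\le a(0)+\epsilon(0)\sigma$ and $T\epsilon(0)<c$. On $[0,T]$, solve
\[
\epsilon'=C_2\epsilon^2,\qquad a'=C_2\epsilon\,(a+\|\ell\|_{L^\infty}),
\]
and put $b(t,x)=a(t)+\epsilon(t)\sigma(x)$. We use Tonelli's delay scheme. Set $\omega^n(t)=\omega_0$ for $t\le0$, and on successive intervals of length $1/n$ define
\[
u^n(t)=\mathcal U[\omega^n(t-1/n),\ell(t)],\qquad\omega^n(t)=\omega_0\circ(\Phi^n_t)^{-1},
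\]
where $\Phi^n$ is the flow of $u^n$. We claim that $|\omega^n|\le b$. If this holds up to time $t-1/n$, then \eqref{eq:speed} applies to $u^n(t)$ with $a(t),\epsilon(t)$, since these functions are nondecreasing. Hence $b$ is nondecreasing along trajectories, while $\omega^n$ is constant along them. The claim follows by induction.

\medskip
(ii) Passage to the limit
\smallskip

By \eqref{eq:speed} and \eqref{eq:local}, the maps $\Phi^n_t$ and their inverses are locally bounded and equicontinuous in $(t,x)$. A subsequence converges locally uniformly to a family $\Phi_t$ of measure-preserving homeomorphisms. Put $\omega(t)=\omega_0\circ\Phi_t^{-1}$. For $\varphi\in C_c(\R^2)$,
\[
\int\omega^n(t)\varphi=\int\omega_0\,\varphi\circ\Phi^n_t\longrightarrow\int\omega(t)\varphi
\]
uniformly in $t$. The kernel of $\cK_0$ is integrable against $\sigma(y)\,dy$, and the fields $\cK_0\omega^n(t)$ are locally equicontinuous. So $\cK_0\omega^n(t-1/n)\to\cK_0\omega(t)$ locally uniformly in $(t,x)$. Passing to the limit in $\Phi^n_t(x)=x+\int_0^tu^n(s,\Phi^n_s(x))\,ds$, we find that $\Phi$ is the flow of $u=\mathcal U[\omega,\ell]$. Thus $u$ is the required solution. Any solution agrees, on successive intervals of fixed length, with one constructed in this way, and so it transports its vorticity.

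\medskip
(iii) Continuity
\smallskip

Apply the argument of (ii) to the exact solutions with data $(\omega^n_0,\ell^n)$. In the integrals $\int\omega_0^n\,\varphi\circ\Phi^n_t$ and $\int_0^t\ell^n(s,\Phi^n_s(x))\,ds$, one factor converges weakly-$*$ and the other uniformly. Every limit point is therefore a solution with data $(\omega_0,\ell)$. By uniqueness, the whole sequence converges.
\end{proof}

Theorem \ref{ThmA} follows, the velocity bound being \eqref{eq:speed} with $\epsilon=0$. So do the positive assertions of Theorem \ref{ThmC}.

\section{Solutions with sublinear velocity}\label{sec:sub}
In this section the vorticity is bounded, and we use constant majorants $M_k=M$. Given the initial velocity $u_0$, call a solution \emph{pinned} if $U_0[u(t)]=U_0[u_0]$ for a.e.\ $t$. The image of a sublinear solution under \eqref{eq:frame} is pinned exactly when
\[
X'(t)=\int\chi(x)u(t,x+X(t))\,dx-U_0[u_0],\qquad X(0)=0 .
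\]
The right side is locally Lipschitz and sublinear in $X$, so there is exactly one such $X$. Each sublinear solution is thus equivalent to exactly one pinned solution.

\subsection{The strain between consecutive scales}
\begin{lemma}\label{lem:strain}
There are symmetric bilinear maps $Q_j$, with values in the $2\times2$ matrices, such that for every solution the difference $S_{j+1}[u]-S_j[u]$ depends only on $\omega$ and satisfies
\[
\frac d{dt}\big(S_{j+1}[u]-S_j[u]\big)=Q_j(u,u).
\]
Moreover,
\begin{equation}\label{eq:Q}
|Q_j(u,v)|\lesssim N_{j+2}[u]N_{j+2}[v],\qquad|Q_j(u,u)|\lesssim E_{j+2}[u]N_{j+2}[u].
\end{equation}
\end{lemma}
\begin{proof}
By scaling, take $j=0$. Each entry of $S_1[u]-S_0[u]$ has the form $\int u\cdot F$, where $F=m(x)Sx$, the function $m\in C_c^\infty(B_2)$ is radial, and $S$ is symmetric and traceless. The field $F$ is orthogonal to the gradient of every homogeneous harmonic polynomial. For degree other than two this follows by integrating in the angle. For degree two it holds because $S_1-S_0$ vanishes on $\cH$. Expanding the Newtonian potential, we conclude that $F=\nabla^\perp\psi+\nabla\Theta$ with $\psi,\Theta$ smooth and vanishing outside $B_2$. Hence
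\[
\int u\cdot F=-\int\omega\psi,\qquad\frac d{dt}\int u\cdot F=\int(u\otimes u):\nabla\nabla^\perp\psi .
\]
Polarizing this quadratic form defines $Q_0$ and gives the first bound. For $q\in\cH$ the field $q\cdot\nabla q$ is a gradient, so $Q_0(q,q)=0$. Thus $Q_0(u,u)=Q_0(u-P_2u,u+P_2u)$, which gives the second bound.
\end{proof}

\subsection{Well-posedness below the threshold}
\begin{theorem}\label{thm:dini}
Let $(\eta_k)_{k\ge0}$ be positive, nonincreasing, and summable, with
\begin{equation}\label{eq:slow}
\sum_{j\le k}2^{j-k}\eta_j\lesssim\eta_k .
\end{equation}
Let $u_0$ be divergence-free, with bounded vorticity $\omega_0$ and $N_k[u_0]\lesssim\eta_k$. Then there is a global pinned sublinear solution with initial vorticity $\omega_0$, and it is the only one on any interval $[0,T]$. It is continuous, $u(0)=u_0$, and $N_k[u(t)]\le C_T\eta_k$ for $t\le T$.
\end{theorem}

This implies the first part of Theorem \ref{ThmB}. Indeed, $\eta_k=2^{-k}h(2^k)$ is nonincreasing and summable, and it satisfies \eqref{eq:slow} if $h(r)/r^\epsilon$ is nondecreasing. In general, replace it by $\max_{j\le k}2^{(j-k)/2}\eta_j$, which has all the required properties.

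\begin{proof}
(i) Every pinned sublinear solution satisfies the bounds
\smallskip

Let $u$ be such a solution on $[0,T]$. In steps (i) and (ii), constants may depend on the solutions and on $T$. By sublinearity, $N_k[u(t)]$ is bounded uniformly in $k$ and $t$. Lemma \ref{lem:energy} with $\tilde u=0$ then gives $\frac d{dt}E_k[u]\lesssim\sup_{j\ge k}E_j[u]$. By Gronwall's inequality,
\[
\sup_{j\ge k}E_j[u(t)]\lesssim\sup_{j\ge k}E_j[u_0]\lesssim\eta_k .
\]
By \eqref{eq:U} and \eqref{eq:slow}, also $2^{-k}|U_k[u(t)]|\lesssim\eta_k$. Since $S_j[u(t)]$ and $S_j[u_0]$ tend to zero as $j\to\infty$, Lemma \ref{lem:strain} gives
\begin{equation}\label{eq:Sk}
S_k[u(t)]=S_k[u_0]-\sum_{j\ge k}\int_0^tQ_j(u,u)\,ds .
\end{equation}
The series converges absolutely, since $|Q_j(u,u)|\lesssim\eta_j$ by \eqref{eq:Q}. In particular $P_0u(t)$ is continuous with $P_0u(0)=P_0u_0$. Hence $u$ is continuous and $u(0)=u_0$.

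Let $\tau_k(t)=\sup_{j\ge k}|S_j[u(t)]|$. For $j\ge k$ we have $N_j[u]\lesssim\eta_k+\tau_k$. So \eqref{eq:Sk} and \eqref{eq:Q} give
\[
\tau_k(t)\lesssim\eta_k+\Big(\sum_j\eta_j\Big)\int_0^t(\eta_k+\tau_k)\,ds .
\]
Therefore $\tau_k\lesssim\eta_k$, and $N_k[u(t)]\lesssim\eta_k$.

\medskip
(ii) Uniqueness
\smallskip

Let $v=u-\tilde u$ be the difference of two pinned sublinear solutions, and put $Y=\sup_k(E_k[v]+|S_k[v]|)$. As $U_0[v]=0$, \eqref{eq:U} gives $N_k[v]\lesssim Y$ for all $k$. The $\Lambda_k$ are bounded, so \eqref{eq:energy} gives $\frac d{dt}E_k[v]\lesssim\mu(Y)$. By \eqref{eq:Sk}, \eqref{eq:Q}, and step (i),
\[
|S_k[v(t)]|\le\sum_{j\ge k}\int_0^t|Q_j(u+\tilde u,v)|\,ds\lesssim\Big(\sum_j\eta_j\Big)\int_0^tY\,ds .
\]
Thus $Y(t)\lesssim\int_0^t\mu(Y)$, and $v=0$.

\medskip
(iii) Existence
\smallskip

The map $u\mapsto U_0[u]+S_N[u]x$ is a normalization. By Theorem \ref{thm:main}, there is a global solution $u^N$ with initial vorticity $\omega_0$ such that
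\[
U_0[u^N(t)]=U_0[u_0],\qquad S_N[u^N(t)]=0 .
\]
In this step, implicit constants depend only on $u_0$ and $(\eta_k)$. Write $E_k=E_k[u^N(t)]$, so that $E_k\lesssim1$. For $0\le n\le N$, put
\[
y(t)=\sum_{k\ge n}m_kE_k,\qquad m_k=2^{-(k-N)_+/2}.
\]
By \eqref{eq:step}, $|S_k[u^N]|\lesssim y$ for $n\le k\le N$, and $|S_k[u^N]|\lesssim k-N$ for $k>N$. By \eqref{eq:U}, $2^{-k}|U_k[u^N]|\lesssim1$. Hence $\Lambda_k\lesssim1+y+(k-N)_+$ for $k\ge n$. Apply Lemma \ref{lem:energy} with $\tilde u=0$, and use $m_k\le2^{(j-k)/2}m_j$ for $j\ge k$. We obtain
\[
y'\lesssim\sum_{j\ge n}\big(1+y+(j-N)_+\big)m_jE_j\lesssim(1+y)y+yL(y).
\]
For the last inequality, split the sum at $j-N=4L(y)$ and use $m_jE_j\lesssim2^{-(j-N)/2}$ in the tail. Thus $y'\lesssim\mu(y)$ as long as $y\le1$, while $y(0)\lesssim\sum_{k\ge n}\eta_k$. By Osgood's lemma, for each $T$ there are $n(T)$ and numbers $\delta_n(T)$, tending to zero as $n\to\infty$, such that
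\begin{equation}\label{eq:uniform}
E_n[u^N(t)]+|S_n[u^N(t)]|\le\delta_n(T)\qquad\text{for }t\le T,\quad N\ge n\ge n(T).
\end{equation}

By \eqref{eq:step} and \eqref{eq:uniform}, $P_0u^N$ is bounded in $L^\infty(0,T;\cH)$ for every $T$. Along a subsequence it converges weakly-$*$ to some $\ell$ on all these intervals. Let $u$ be the global solution with initial vorticity $\omega_0$ and $P_0u=\ell$. It is pinned, and it inherits \eqref{eq:uniform} by the third part of Theorem \ref{thm:main}, applied with the normalization $P_0$. With \eqref{eq:U}, this gives $N_k[u(t)]\to0$ uniformly in $t\le T$. By \eqref{eq:local}, the fields $2^{-k}u(t,2^k\cdot)$ are equicontinuous on $B_0$, so they tend to zero uniformly. Hence $u$ is sublinear.
\end{proof}

\subsection{Symmetry breaking from infinity}
We now construct a vorticity whose far field screens any small strain imposed near the origin. We begin with a formula for vorticities which are odd in both variables. Let
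\[
\kappa(y)=\partial_1K_1(-y)=\frac{y_1y_2}{\pi|y|^4}.
\]
The functions $K_1$, $K_2$, and $\partial_2K_1=\partial_1K_2$ are each even in at least one variable, and $\partial_2K_2=-\partial_1K_1$. So if $f$ is bounded, odd in both variables, and compactly supported away from the origin, then
\begin{equation}\label{eq:odd}
\int\big(K(-y)+\nabla K(-y)x\big)f(y)\,dy=\Big(\int\kappa f\,dy\Big)Dx .
\end{equation}

\begin{theorem}\label{thm:nonunique}
Let $h$ be as in the second part of Theorem \ref{ThmB}. There are $\delta>0$ and a smooth, $4$-fold symmetric, divergence-free $u_0$ with the following properties. It vanishes on $B_1$, satisfies $|u_0(x)|\le h(|x|)$ elsewhere, and its vorticity $\omega_0$ tends to zero at infinity. For every $s\in C^\infty([0,1])$ with
\[
s(0)=0,\qquad\int_0^1|s'|^2\,dt\le\delta^2/6,
\]
the solution on $[0,1]$ with initial vorticity $\omega_0$ and $P_0u(t)=s(t)Dx$ is sublinear, and $u(0)=u_0$.
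\end{theorem}

These solutions are pinned and distinct, so the second part of Theorem \ref{ThmB} follows. Only the one with $s=0$ is $4$-fold symmetric.

\begin{proof}
(i) The data
\smallskip

In polar coordinates, let $\psi=\rho(r)\sin4\theta$ and $g=\Delta\psi$, where $\rho\in C_c^\infty((1,2))$ satisfies $12\int\rho\,r^{-3}dr=1$. Define
\[
W(\lambda)=\int g(y)\,(Dx\cdot\nabla\kappa)\big|_{x=e^{\lambda D}y}\,dy .
\]
We have $Dx\cdot\nabla\kappa=-\pi^{-1}r^{-2}\sin4\theta$ and $\Delta(r^{-2}\sin4\theta)=-12r^{-4}\sin4\theta$, so $W(0)=1$. Fix $\delta\in(0,1/10]$ such that $W\ge3/4$ and $\delta|W'|\le1/4$ on $[-\delta,\delta]$. For $j\ge1$ and a small $\epsilon>0$, put
\[
R_j=64^j,\qquad c_j=\epsilon\min\Big(\frac1j,\frac{h(R_j)}{R_j}\Big),\qquad u_0(x)=\sum_{j\ge1}c_jR_j(\nabla^\perp\psi)(x/R_j).
\]
Then $c_j/64\le c_{j+1}\le c_j$ and $\sum c_j^2\le2\epsilon^2$. The sequence $h(R_j)/R_j$ is nonincreasing and not summable, so $\sum c_j=\infty$ by Cauchy's condensation test. The terms of $u_0$ have disjoint supports. For small $\epsilon$, the field $u_0$ therefore has the stated properties, and $\omega_0=\sum_jc_jg(\cdot/R_j)$. Below, implicit constants depend only on $g$.

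\medskip
(ii) The strain acting on the $j$-th piece
\smallskip

Let $u$ be the solution with $P_0u=s(t)Dx$ whose initial vorticity is either $\omega_0$ or the sum of its first $n$ terms. In the latter case we consider only $j\le n$. Let $\omega_j(t)$ be the $j$-th term transported by the flow. By Example \ref{ex:sym}, it is odd in both variables. Assume for the moment that, for some $\tau\le1$,
\begin{equation}\label{eq:boot}
\operatorname{supp}\omega_j(t)\subset\{R_j/2\le|x|\le4R_j\}\qquad\text{for all }j\text{ and }t\le\tau .
\end{equation}
On $B_1$, the field $\cK_0\omega$ is then a convergent sum of gradients of homogeneous harmonic polynomials of degree at least three. Hence $P_0\cK_0\omega=0$ and $u=sDx+\sum_i\cK_0\omega_i$. Define
\[
s_1=s,\qquad s_{j+1}=s_j-\int\kappa\,\omega_j\,dy .
\]
By \eqref{eq:odd},
\[
u=s_jDx+\sum_{i<j}K*\omega_i+\sum_{i\ge j}\cK_0\omega_i .
\]
Let $R_j/2\le|x|\le R_{j+1}/2$. A term with $i<j$ is $O(c_iR_i^2/R_j)=O(c_jR_i)$. The terms with $i=j,j+1$ are $O(c_jR_j)$, and a term with $i\ge j+2$ is $O(c_jR_j^2/R_i)$. Therefore
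\begin{equation}\label{eq:linear}
|u(t,x)-s_j(t)Dx|\lesssim c_jR_j,\qquad R_j/2\le|x|\le R_{j+1}/2 .
\end{equation}

Put $X_j(t,y)=\Phi_t(R_jy)/R_j$ for $y\in\operatorname{supp}g$, and $\lambda_j(t)=\int_0^ts_j$. Since $\kappa$ is homogeneous of degree $-2$,
\begin{equation}\label{eq:rec}
s_{j+1}=s_j-c_j\int g(y)\,\kappa(X_j(t,y))\,dy .
\end{equation}
As $\int g\kappa=0$, we have $s_j(0)=0$ for all $j$. If $|s_j|\le\delta$ on $[0,\tau]$, then \eqref{eq:linear} gives
\begin{equation}\label{eq:Xj}
\partial_tX_j=s_jDX_j+O(c_j),\qquad X_j=e^{\lambda_jD}y+O(c_j).
\end{equation}
Differentiating \eqref{eq:rec} in time, we then find
\begin{equation}\label{eq:goursat}
s_{j+1}'=s_j'-c_jW(\lambda_j)s_j+O(c_j^2).
\end{equation}

\medskip
(iii) A Lyapunov functional in the scale
\smallskip

Let $J_j=\int_0^\tau e^{-t}|s_j'|^2dt$, so that $|s_j|^2\le3J_j$ on $[0,\tau]$. Suppose that $J_j\le\delta^2/3$. Then $|s_j|\le\delta$ and $|\lambda_j|\le\delta$. By \eqref{eq:goursat} and an integration by parts,
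\begin{align*}
J_{j+1}-J_j&=-c_j\int_0^\tau e^{-t}W(\lambda_j)(s_j^2)'\,dt+O(c_j^2)\\
&=-c_je^{-\tau}W(\lambda_j(\tau))s_j(\tau)^2-c_j\int_0^\tau e^{-t}\big(W(\lambda_j)-W'(\lambda_j)s_j\big)s_j^2\,dt+O(c_j^2).
\end{align*}
By the choice of $\delta$,
\begin{equation}\label{eq:lyap}
J_{j+1}\le J_j-\frac{c_j}2\int_0^\tau e^{-t}s_j^2\,dt+Cc_j^2 .
\end{equation}
Now $J_1\le\delta^2/6$, and $C\sum c_j^2\le\delta^2/6$ for small $\epsilon$. By induction, $J_j\le\delta^2/3$ for all $j$. For small $\epsilon$, \eqref{eq:Xj} then gives $0.8\le|X_j|\le3$, which strictly improves \eqref{eq:boot}.

For the data with $n$ terms, a continuity argument now proves \eqref{eq:boot} with $\tau=1$. Let $n\to\infty$. By the convergence of the flows in Theorem \ref{thm:main}, \eqref{eq:boot} holds with $\tau=1$ for the data $\omega_0$ as well. All the estimates above therefore apply to that solution on $[0,1]$.

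\medskip
(iv) The strain vanishes at infinity
\smallskip

Let $a_j=\|s_j\|_{L^2(0,1)}^2$. Summing \eqref{eq:lyap} gives $\sum c_ja_j<\infty$, and \eqref{eq:rec} gives $|a_{j+1}-a_j|\lesssim c_j$. Hence
\[
\sum_j|a_{j+1}^2-a_j^2|\lesssim\sum_j(c_ja_j+c_j^2)<\infty .
\]
So $a_j$ converges, and the limit is zero because $\sum c_j=\infty$. Since $\|s_j\|_{L^\infty}^2\le2\|s_j\|_{L^2}\|s_j'\|_{L^2}$ and $J_j$ is bounded, $s_j\to0$ uniformly on $[0,1]$. By \eqref{eq:linear}, $u$ is sublinear. Finally, $u(0)$ and $u_0$ have the same vorticity and $P_0u(0)=0=P_0u_0$, so they are equal.
\end{proof}

\section{Breakdown for growing vorticity}\label{sec:blow}
It remains to prove the last assertion of Theorem \ref{ThmC}. Here $\cP$ is again the projection from the introduction.

\begin{theorem}\label{thm:blow}
There is no solution on $[0,8]$ with $\omega_0=\sigma(x)\sgn(x_1x_2)$ and $\cP u=0$.
\end{theorem}
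\begin{proof}
Let $u$ be a solution on $[0,T]$. Constants may depend on $u$. By Example \ref{ex:sym}, $\omega$ is odd in both variables. The quadrants are invariant, so $\kappa\omega\ge0$, and $\omega(t,x)=\sigma(\Phi_t^{-1}(x))$ in the first quadrant. Choose $k$ with $2^{k-1}<|x|\le2^k$, and compare $\cK_0\omega$ with $\cK_k\omega$. By \eqref{eq:odd} and \eqref{eq:local},
\begin{equation}\label{eq:hyperbolic}
u(t,x)=-I(t,|x|)Dx+O\big(|x|\sigma(x)\big),\qquad I(t,r)=\int_{1<|y|<r}\kappa(y)\omega(t,y)\,dy,
\end{equation}
for $|x|\ge2$. If $\omega$ is bounded, the same argument gives the error $O(|x|)$.

Let $\Omega=\{0<x_2<x_1\}$. Call a positive continuous function $a$ on $[0,T]$ a \emph{lower bound} if there is $R$ such that
\[
\omega(t,x)\ge a(t)\sigma(x)\qquad\text{for }t\le T,\ x\in\Omega,\ |x|\ge R .
\]
By \eqref{eq:speed}, $\sigma$ changes by at most a bounded factor along trajectories. So some constant $a_0\in(0,1/2]$ is a lower bound. We claim that if $a$ is a lower bound, then so is $\frac12\exp(\frac14\int_0^ta)$.

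Integrating over $\Omega$ and its three reflections, we get
\[
I(t,|x|)\ge\Big(\frac1\pi-o(1)\Big)a(t)\,\sigma(x)\log|x|\qquad\text{as }|x|\to\infty,
\]
uniformly in $t$. By \eqref{eq:hyperbolic}, for large $x\in\overline\Omega$,
\[
u_1\le-\frac{a(t)}4\,x_1\log x_1\,\log\log x_1,\qquad\text{and}\qquad u_2-u_1>0\ \text{ if }x_1=x_2 .
\]
Hence the backward trajectory from a distant point $x\in\Omega$ at time $t$ stays in $\Omega$, and its first coordinate only gets larger. Along it, $\gamma=\log\log x_1$ satisfies $\gamma'\le-a\gamma/4$. Therefore
\[
\omega(t,x)\ge\gamma(0)\ge\exp\Big(\frac14\int_0^ta\Big)\log\log x_1\ge\frac12\exp\Big(\frac14\int_0^ta\Big)\sigma(x)
\]
for large $x\in\Omega$. This proves the claim.

Starting from $a_0$, we obtain a nondecreasing sequence of lower bounds $a_{n+1}=\frac12\exp(\frac14\int_0^ta_n)$. It is uniformly bounded by \eqref{eq:class}. Its limit is a bounded solution of $a'=a^2/4$, $a(0)=1/2$, on $[0,T]$. That solution is $4/(8-t)$, so $T<8$.
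\end{proof}

\section{Further directions}
\subsubsection*{Existence above the threshold}
Theorem \ref{ThmB} identifies the growth rates for which sublinear solutions are always unique. It leaves open the exact rate up to which at least one sublinear solution exists.

\subsubsection*{Limits of compactly supported flows}
Which functions $\ell$ in Theorem \ref{ThmA} arise from limits of Yudovich solutions whose initial vorticities are uniformly bounded and converge locally to $\omega_0$?

\subsubsection*{The nature of the breakdown}
Theorem \ref{thm:blow} shows that the solution leaves the class \eqref{eq:class}. We have not shown that its vorticity becomes unbounded on a compact set. It is also open whether the double logarithm can be improved under $m$-fold symmetry with $m\ge3$, where the large-scale strain is absent.

\end{document}
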